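\documentclass[a4paper,12pt,reqno,oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{geometry,amsmath,amssymb,amsthm,enumerate,url}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\numberwithin{equation}{section}

\newcommand{\Af}{\mathbb{A}_f}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bL}{\mathbb{L}}
\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\Sht}{\widetilde{\Sh}}
\newcommand{\Shb}{\overline{\Sh}}
\newcommand{\an}{\mathrm{an}}
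\newcommand{\adeg}{\widehat{\deg}\,}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Lie}{Lie}

\title[Unlikely intersections with Hecke--facteur families]{Unlikely intersections with Hecke--facteur families in arbitrary Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a Hodge generic curve in a Shimura variety with no one-dimensional factor meets the union of all non-trivial Hecke--facteur families in a finite set. We assume no conjecture on Galois orbits and no condition at the boundary, and the Shimura variety need not be of abelian type. Daw and Orr proved this conditionally for one family at a time, the simplest being the family of $E\times{}$CM curves in $\cA_2$.

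We also treat subvarieties of higher dimension. For example, in a simple Shimura variety of type $E_7$, these families have non-dense intersection with every Hodge generic subvariety of dimension at most $16$.
\end{abstract}

\maketitle

\section{Introduction}

Let $(G,X)$ be a Shimura datum and let $\pi\colon X^+\to S=\Gamma\backslash X^+$ be the uniformisation of a component of an associated Shimura variety. Let $V\subset S$ be an irreducible closed subvariety over $\C$ which is \textbf{Hodge generic}, that is, lies in no proper special subvariety. According to the Zilber--Pink conjecture, the points of $V$ which lie on special subvarieties of codimension greater than $\dim V$ are not Zariski dense in~$V$.

Daw and Orr \cite{DO21} studied this question for the following special subvarieties. A \textbf{facteur datum} is a Shimura subdatum $(H,X_H^+)$ together with a decomposition $H^{\mathrm{der}}=H_1H_2$ as an almost direct product over $\Q$. It gives a splitting $X_H^+=X_1^+\times X_2^+$. Its \textbf{Hecke--facteur family} consists of the subvarieties
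\[ \pi\bigl(g(X_1^+\times\{x_2\})\bigr),\qquad g\in G(\Q)_+,\quad x_2\in X_2^+\text{ pre-special}. \]
The datum and the family are \textbf{trivial} if $X_2^+$ is a point. The basic example is the family of $E\times{}$CM curves in $\cA_2$, along which the abelian surface has a CM elliptic curve as an isogeny factor.

Daw and Orr showed that a Hodge generic curve over $\Qbar$ in $\cA_2$ has finitely many $E\times{}$CM points if it passes through the zero-dimensional cusp \cite[Theorem~1.1]{DO21}. For a curve in a general Shimura variety and the generic points of one Hecke--facteur family of codimension at least $2$, they deduced finiteness from a conjectural lower bound for Galois orbits \cite[Theorem~1.6]{DO21}. The purpose of this paper is to obtain an unconditional result in that general setting.

\subsection{Statement of main theorems}

Call a facteur datum \textbf{essential} if $\dim X_2^+\geq 2$, or if $\dim X_2^+=1$ and $H_2$ is not normal in $G$. If no $\Q$-simple factor of $(G^{\mathrm{ad}},X^+)$ has a one-dimensional domain, then every non-trivial datum is essential.

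\begin{theorem}\label{thm:curves}
Let $S$ be a component of any Shimura variety and let $V\subset S$ be a Hodge generic curve. Let $\Sigma$ be the union of the members of the Hecke--facteur families of all essential facteur data.

Then $V\cap\Sigma$ is finite.
\end{theorem}

Thus, in the absence of one-dimensional factors, the Zilber--Pink conjecture for curves is reduced to the special subvarieties which are non-facteur in the sense of Ullmo \cite{Ull07}.

To state the result in higher dimension, put $\fg=\Lie G^{\mathrm{ad}}$. A point $x\in X^+$ has a Mumford--Tate group $H_x\subset G^{\mathrm{ad}}$ and gives a Hodge decomposition $\fg_\C=\fg_x^{-1}\oplus\fg_x^0\oplus\fg_x^1$, in which $\fg_x^{-1}$ is the tangent space at $x$. For a subspace $U\subset\fg_x^{-1}$, put
\[ \kappa(U)=\codim_{\fg_x^1}\{\eta\in\fg_x^1:[\eta,U]=0\}. \]
Let $U_x$ be the largest $H_x(\C)$-stable subspace of $\fg_x^{-1}$. We call $\kappa(s)=\kappa(U_x)$ the \textbf{facteur codimension} of $s=\pi(x)$.

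\begin{theorem}\label{thm:general}
Suppose that $G^{\mathrm{ad}}$ is $\Q$-simple, and let $V\subset S$ be a Hodge generic subvariety.

Then $\{s\in V(\C):\kappa(s)>\dim V\}$ is not Zariski dense in $V$.
\end{theorem}

On every member of a non-trivial Hecke--facteur family we have $\kappa\geq h^\vee-1$, where $h^\vee$ is the dual Coxeter number of the simple factors of $\fg_\C$ (Lemma~\ref{lem:kappa}). Hence the union of all these families has non-dense intersection with $V$ as soon as
\[ \dim V\leq h^\vee-2. \]
This bound is $10$ in type $E_6$ and $16$ in type $E_7$. It is the whole range predicted by the conjecture for families with $(H_1,H_2)$ of real type $(\mathrm{SU}(5,1),\mathrm{SL}_2)$ in the $16$-dimensional exceptional domain, or $(\mathrm{SO}(10,2),\mathrm{SL}_2)$ in the $27$-dimensional one. More generally, Theorem~\ref{thm:general} gives the whole predicted range whenever the centraliser of $\fh_2^{-1}$ in $\fg^1$ is $\fh_1^1$, where $\fh_i=\Lie H_i$.

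Both theorems rest on a bound for heights and Galois orbits, which also covers the borderline case $\kappa(s)=\dim V$. Fix a lattice $\Lambda\subset\fg$. Let $T_x$ be the connected centre of $H_x$, and let $e_\chi$ be the projectors onto its weight spaces $\fg_\chi\subset\fg_{\Qbar}$. The \textbf{complexity} $\Delta(s)$ is the least positive integer $\Delta$ such that the entries of every $\Delta e_\chi$, in a basis of $\Lambda$, are algebraic integers. For $s\in S(\Qbar)$, let $d(s)$ be its degree and $h(s)$ its logarithmic Weil height on the Baily--Borel compactification, each replaced by $2$ if it is smaller than~$2$.

\begin{theorem}\label{thm:orbits}
Suppose that $G^{\mathrm{ad}}$ is $\Q$-simple of real rank at least $2$. Let $V\subset S$ be a Hodge generic subvariety of positive dimension defined over $\Qbar$.

Then there are a dense Zariski open subset $V^\circ\subset V$ and $\delta>0$ such that every $s\in V^\circ(\Qbar)$ with $\kappa(s)\geq\dim V$ satisfies
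\[ d(s)\gg\Delta(s)^\delta\qquad\text{and}\qquad h(s)\ll_\epsilon d(s)^\epsilon\quad\text{for all }\epsilon>0. \]
\end{theorem}

We do not prove the full Zilber--Pink conjecture for curves. Theorem~\ref{thm:curves} leaves out the trivial families, that is, the Hecke translates of one arbitrary special subvariety. It also leaves out their products with the special points of a one-dimensional factor of $S$. No claim of effectivity is made.

\subsection{Previous results}

Orr \cite{Orr21} obtained partial results for trivial families. Daw and Orr \cite{DO23} later proved large Galois orbits for unlikely intersections of PEL type on curves in $\cA_g$ with multiplicative degeneration. The boundary hypothesis in \cite[Theorem~1.1]{DO21} was removed in a preprint of OpenAI \cite{OAIa}, and the other special curves in $\cA_2$ were treated in its companions (see \cite{OAIb}). Papas \cite{Pap26} has proved the conjecture for curves in $Y(1)^3$.

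The proof in \cite{OAIa} uses the $j$-invariant of the non-CM elliptic factor and the period theorem of Gaudron and R\'emond, so it depends on the presence of abelian varieties. For arbitrary Shimura varieties, the closest earlier result is the Andr\'e--Oort conjecture, proved by Pila, Shankar and Tsimerman \cite{PST21}. It corresponds to the points with $\kappa(s)=\dim S$ in Theorem~\ref{thm:general}. We use it, together with their bound for the heights of special points. For subvarieties of a simple Shimura variety which are not defined over $\Qbar$, the Zilber--Pink conjecture is known \cite{A26}, so the new content of our theorems lies over $\Qbar$.

\subsection{Strategy}

The space $U_x$ defines a subspace $U_s$ of the tangent space at $s$, and we estimate its Arakelov degree in two ways.

On one hand, the degree is at most a negative multiple of $h(s)$, up to a constant. This follows from Griffiths' curvature formula and the Ax--Schanuel theorem. The idea of deriving a height inequality from functional transcendence, by way of a big line bundle, comes from Habegger \cite{Hab09}.

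On the other hand, $\det U_s$ is flat along a special subvariety through $s$, so its degree can be computed at a special point. To control finite places we use norms from $p$-adic Hodge theory, following \cite{PST21}.

It remains to bound $\Delta(s)$ in terms of $d(s)$ and $h(s)$. Like Binyamini, Schmidt and Yafaev \cite{BSY23} in the case of special points, we count the translates of $s$ under $T_x(\Af)$. They all have the same Galois representation, and we count them by applying the Bombieri--Pila determinant method on \'etale covers. Covers were used in this way by Ellenberg, Lawrence and Venkatesh \cite{ELV23}, Brunebarbe and Maculan \cite{BM24} and Chiu \cite{Chi26}. The last paper records Ullmo's suggestion of iterating a Hecke correspondence in order to compare heights. The Pila--Zannier method, as developed in \cite{HP16,DR18}, then completes the proof.

\subsection{Outline of paper}

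Section~\ref{sec:prelim} collects the geometric and $p$-adic inputs. Sections \ref{sec:complexity} and~\ref{sec:galois} concern the torus $T_x$ and the Galois action. In Section~\ref{sec:main} we deduce Theorems \ref{thm:curves} and~\ref{thm:general} from Theorem~\ref{thm:orbits}. Section~\ref{sec:count} contains the determinant argument and Section~\ref{sec:height} the height inequality. They are combined in Section~\ref{sec:orbits} to prove Theorem~\ref{thm:orbits}.

\section{Preliminaries}\label{sec:prelim}

Implied constants, and the constants $C$ and $c$, are positive and may change from line to line. They depend only on $S$, $V$ and the auxiliary choices made below. We regard $\Qbar$ as a subfield of $\C$ and put $n=\dim S$.

\subsection{Facteur codimension}

\begin{lemma}\label{lem:kappa}
Let $s=\pi(x)$ and let $Z$ be the smallest special subvariety containing $s$.
\begin{enumerate}[(a)]
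\item $U_x$ is a sum of weight spaces of $T_x$.
\item $\dim U_x\leq\kappa(s)\leq\codim Z$, and $\kappa\geq\kappa(s)$ on $Z$.
\item If $x=g(x_1,x_2)$ for a facteur datum, with $x_2$ pre-special, then $U_x\supset\Ad(g)\fh_2^{-1}$.
\item Suppose that $G^{\mathrm{ad}}$ is $\Q$-simple and $\kappa(s)\neq0$. Then $\kappa(s)\geq h^\vee-1$. If $\kappa(s)=1$, then $S$ is a curve and $s$ is special.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Write the Hodge cocharacter as a sum of rational cocharacters $\mu_T$ of $T_x$ and $\mu'$ of $H_x^{\mathrm{der}}$. Since $\mu'$ has trace zero in every representation, all non-zero $H_x$-stable subspaces of $\fg_\chi$ have the same mean Hodge degree. If $\fg_\chi\cap U_x\neq0$, this mean is $-1$, and so $\fg_\chi\subset\fg_x^{-1}$.

(b) The first inequality holds because $[\bar u,u]\neq0$ for non-zero $u\in\fg_x^{-1}$. The second holds because $[(\Lie H_x)^1,U_x]\subset U_x\cap\fg^0_x=0$. If $x'\in H_x(\R)x$, then $U_x$ lies in $\fg_{x'}^{-1}$, has the same value of $\kappa$ there, and is stable under $H_{x'}\subset H_x$.

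(c) The group $g^{-1}H_xg$ acts on $\fh_2$ through the Mumford--Tate torus of $x_2$, which preserves $\fh_2^{-1}$.

(d) The rank of $\eta\mapsto[\eta,u]$ on $\fg^1$ is a lower semicontinuous function of $u\in\mathbb{P}(\fg^{-1})$, invariant under the Levi subgroup with Lie algebra $\fg^0$. It is therefore least when $u$ is a root vector for a long root $-\theta$. It then counts the roots $\alpha$ of $\fg^1$ with $\langle\alpha,\theta^\vee\rangle>0$. Apart from $\theta$ there are $2h^\vee-4$ roots of $\fg$ with this property, and exactly one of each pair $\{\alpha,\theta-\alpha\}$ occurs in $\fg^1$. This gives the inequality.

If $\kappa(s)=1$, the type is therefore $A_1$. The $\Q$-torus $T_x$ is non-trivial by (a), so its centraliser is a torus. Hence $s$ is special and $\kappa(s)=n$.
\end{proof}

\subsection{Shimura varieties}

From now on, except in the proof of Theorem~\ref{thm:curves}, $G$ is adjoint and $\Q$-simple. Our theorems are insensitive to the level and to the lattice, so we choose these as follows. We take $\Lambda$ with $[\Lambda,\Lambda]\subset\Lambda$, and an odd prime $\ell$ at which $G$ splits. We let $K=\prod K_p$ be the subgroup of $G(\Af)$ which stabilises $\Lambda\otimes\hat\Z$ and acts trivially modulo $\ell$.

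The group $1+\ell\,\overline{\Z}_\ell$ is torsion-free. So if the eigenvalues of an element of $G(\Q_\ell)$ lie in this group, its image in a quotient of an algebraic subgroup containing it is trivial or has infinite order. We refer to this as \emph{neatness}.

Let $\Sh=\Sh_K(G,X)$, over its reflex field $E$, and let $S$ be the identity component. The limit $\Sht$ over all levels has complex points $G(\Q)\backslash X\times G(\Af)$. The group $G(\Af)$ acts on it on the right by $E$-automorphisms, and $\Sht\to\Sh$ is a $K$-torsor \cite{Del79}.

Fix a smooth projective toroidal compactification $\Shb$ over $E$ whose boundary $D$ has simple normal crossings. Let $\cV$ be the filtered logarithmic connection on $\Shb$ attached to $\fg$. The Kodaira--Spencer map identifies $\gr^{-1}\cV$ with the logarithmic tangent bundle $\cT$. The bundle $\omega=\det\cT^\vee$ is pulled back from an ample bundle on the Baily--Borel compactification $\Sh^*$ \cite{Mum77}.

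If $(H,X_H)$ is a subdatum, with reflex field $E_H$, then $\End_H(\fg)$ acts on the pullback of $\cV$ to the Shimura variety of $H$, by horizontal filtered endomorphisms defined over $E_H$. For any embedding $v\colon\Qbar\to\C$, the $v$-conjugates of all these objects are objects of the same kind for inner twists of $G$ and $H$ \cite[II.4--5, III.5]{Mil90}. Thus $\cV$ has a Hodge metric at every archimedean place, and Hecke operators preserve it. At every such place, the weight spaces of a central torus of $H$ are mutually orthogonal and compatible with the Hodge decomposition.

\subsection{Anomalous subvarieties}

Let $X^\vee$ be the compact dual of $X^+$.

\begin{lemma}\label{lem:AS}
Let $V\subset S$ be Hodge generic. There is a proper closed subset $V^\an\subset V$ with the following property. If $Y\subset X^\vee$ is algebraic and $\dim Y\leq n-\dim V$, then $\pi$ maps every positive-dimensional component of $Y\cap\pi^{-1}(V)$ into $V^\an$.
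\end{lemma}

\begin{proof}
For an irreducible $W\subset V$, let $\langle W\rangle$ be its weakly special closure. Let $V^\an$ be the union of all positive-dimensional $W$ with
\[ \dim\langle W\rangle-\dim W<n-\dim V. \]
This union is Zariski closed \cite[Theorem~7.2]{DR18}. For such a $W$ we have $\langle W\rangle\neq S$, so $W$ lies in a proper special subvariety because $G$ is $\Q$-simple. There are only countably many special subvarieties, so $V^\an\neq V$.

Let $A$ be a component as in the statement and let $W$ be the Zariski closure of $\pi(A)$. The Ax--Schanuel theorem \cite[Theorem~1.1]{MPT19}, applied in $\langle W\rangle$, gives $\dim Y+\dim W\geq\dim\langle W\rangle+\dim A$. Hence $W\subset V^\an$.
\end{proof}

\subsection{Heights and fundamental sets}\label{sec:heights}

Give $\cT$ norms $\|\cdot\|_v$, using the Hodge metrics at the archimedean places and a fixed model of $(\Shb,\cT)$ over $\cO_E$ at the others. If $U\subset\cT_s$ is a subspace defined over a number field $k$ and $u$ generates $\det U$, put
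\[ \adeg U=-\frac1{[k:\Q]}\sum_v\log\|u\|_v, \]
where $v$ runs over the embeddings of $k$ into $\C$ and into all the fields $\C_p$.

The Hodge metrics have logarithmic singularities along $D$ \cite{Mum77}. By concavity of the logarithm, replacing them with continuous metrics changes $\adeg U$ by $O(\log h(s))$. We may therefore normalise the height by $h(s)=\max\{2,\adeg\omega_s\}$, which alters it by a bounded factor. We record two consequences of the height machine.
\begin{enumerate}[(H1)]
\item We have $\adeg U\leq Ch(s)$ for all $U\subset\cT_s$. Indeed, $\cT$ is a subbundle of a sum of line bundles, and every Weil height on $\Shb$ is $O(h)$ on $\Sh$.
\item For fixed $a\in G(\Af)$, the values of $\adeg\omega$ at the images of $\tilde s\in\Sht(\Qbar)$ and $\tilde sa$ differ by $O(1)$. Indeed, the Hecke correspondence extends to $\Sh^*$ and preserves $\omega$ and its Hodge metrics.
\end{enumerate}

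Choose finitely many systems $z=(z_1,\dots,z_n)$ of rational functions over $\Qbar$, each of which identifies an open subset of $\Shb(\C)$ with the unit polydisc and $D$ with a union of coordinate hyperplanes. We require the regions $\max|z_j|<1/4$ to cover $\Shb(\C)$, and we call these regions \emph{charts}. By Liouville's inequality, if $s\in\Sh(\Qbar)$ lies in a chart and $z_j$ is one of the coordinates defining $D$, then
\begin{equation}\label{eq:liouville}
|z_j(s)|\geq\exp(-Cd(s)h(s)).
\end{equation}

Restrict the arguments of the boundary coordinates to $[0,2\pi)$ and lift the charts of $S$ to $X^+$. Let $\cF$ be the union of these lifts. Then $\pi(\cF)=S$, and $\pi|_\cF$ is definable in $\R_{\mathrm{an},\exp}$ by the nilpotent orbit theorem. Holomorphic maps from products of discs and half-planes to $X^+$ are uniformly Lipschitz for the invariant metrics, by the Schwarz--Pick lemma. So \eqref{eq:liouville} gives the following.

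\begin{lemma}\label{lem:depth}
If $x\in\cF$ and $s=\pi(x)$ is algebraic, then $x$ is at distance $O(\log(d(s)h(s)))$ from a fixed base point. Consequently the Hodge norm on $\fg_\C$ at $x$ is within a factor $(d(s)h(s))^C$ of a fixed norm. \qed
\end{lemma}

\subsection{Hodge--Tate norms}

Let $\bL$ be the $\Z_p$-local system on $\Sh$ attached to $\Lambda\otimes\Z_p$. By \cite[Theorem~1.2]{DLLZ23}, $\bL$ is de Rham and $D_{\mathrm{dR}}(\bL)$ is canonically isomorphic to $\cV$. The isomorphism descends to canonical models and is compatible with tensor operations, Hecke operators and morphisms of Shimura data.

Let $\tilde s\in\Sht(\Qbar)$ lie over $s$, and let $v\colon\Qbar\to\C_p$. The point $\tilde s$ identifies $\bL_s$ with $\Lambda\otimes\Z_p$. After we fix a generator of $\Z_p(1)$, the Hodge--Tate comparison in degree $-1$ becomes an injection
\[ \iota_{\tilde s}\colon\cT_s\otimes_v\C_p\longrightarrow\fg\otimes\C_p. \]
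Let $|\cdot|_v$ be the pullback of the norm with unit ball $\Lambda\otimes\cO_{\C_p}$. We use the same notation on exterior powers.

\begin{proposition}\label{prop:HT}
These maps have the following properties.
\begin{enumerate}[(i)]
\item Identify the tangent spaces at $\tilde s$ and $\tilde sg$ by means of $g\in G(\Af)$. Then $\iota_{\tilde sg}=\Ad(g_p)^{-1}\iota_{\tilde s}$.
\item If $\tilde s$ comes from a subdatum $(H,X_H)$ and $e\in\End_H(\fg)\otimes\Qbar$, then $\iota_{\tilde s}\circ e=v(e)\circ\iota_{\tilde s}$.
\item Let $Z$ be a component of $\Sh_{K\cap H(\Af)}(H,X_H)$ over $\Qbar$. Let $u$ be the image in $\bigwedge^r\cT|_Z$ of a horizontal section of $\bigwedge^r\cV|_Z$. Then $|u(z)|_v$ is independent of $z\in Z(\Qbar)$.
\item If $G$ has real rank at least $2$, then for all $p$, $v$, $s$ and $\xi\neq0$,
\[ \bigl|\log|\xi|_v-\log\|\xi\|_v\bigr|\leq C\,\frac{\log p}{p}. \]
\end{enumerate}
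\end{proposition}

\begin{proof}
Parts (i) and (ii) restate the compatibilities above.

For (iii), take the largest geometrically constant subsystem of $\bigwedge^r\bL|_Z$. It is pulled back from a Galois representation of a field of definition of $Z$. By comparing ranks, its $D_{\mathrm{dR}}$ is the subconnection spanned by the horizontal sections. Since $D_{\mathrm{dR}}$ commutes with pullback, $\iota(u(z))$ is the same vector in this representation tensored with $\C_p$ for every~$z$.

For (iv), first fix $p$. The monodromy of $\bL$ along $D$ is unipotent. The maps $\iota$ are the fibres of the first step $\cT\otimes\hat\cO(1)\to\bL\otimes\hat\cO$ of the Hodge--Tate filtration, which is locally a direct summand on the pro-Kummer-\'etale site of $\Shb$ (\cite[\S3]{DLLZ23}, \cite[\S4.2]{RC22}). Finitely many log affinoid perfectoids cover the proper space $\Shb$, and on each of them the inclusion and a retraction are bounded. So the left side of (iv) is bounded for each $p$, and we may suppose that $p$ is large.

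We now use the theorem of Esnault and Groechenig \cite[\S7 and Appendix]{PST21}, which applies because the real rank is at least $2$. It says that, for large $p$, $\bL(-1)$ is associated with a logarithmic Fontaine--Laffaille module $M$ on our model of $\Shb$, with weights in $[0,2]$. By construction, after an unramified base change $M$ is a direct sum of integral models of rigid connections, and these models are chosen independently of $p$. The association is compatible with tensor products and with $D_{\mathrm{dR}}$ \cite[\S2]{PST21}.

The geometrically irreducible summands of $\cV$ are pairwise non-isomorphic. Hence $M$ differs from a fixed integral model of $\cV$ by a scalar on each summand. Both lattices are self-dual for the Killing form, so these scalars are units. Thus $\|\cdot\|_v$ is the norm defined by $\gr^0M$.

Specialise $M$ at $s$. By \cite[Theorem~5]{Fal99}, which allows arbitrary ramification, the filtered map $M_s\otimes A_{\mathrm{cris}}\to\bL_s(-1)\otimes A_{\mathrm{cris}}$ is injective on associated graded modules, with cokernel killed by the square of Fontaine's period $t$. In degree $0$ it is $\iota_{\tilde s}$. The class of $t^2$ in $\gr^2A_{\mathrm{cris}}\cong\cO_{\C_p}$ has valuation $2/(p-1)$. Therefore
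\[ p^{-2/(p-1)}\|\xi\|_v\leq|\xi|_v\leq\|\xi\|_v. \qedhere \]
\end{proof}

The errors in (iv) are not summable over $p$. The following observation removes all but finitely many of them.

\begin{lemma}\label{lem:round}
Let $k$ be a number field of degree $d$. For each $p$ and each $v\colon k\to\C_p$, let $\varepsilon_v\in\log|v(k^\times)|$ satisfy $\varepsilon_v\leq C(\log p)/p$. Then $d^{-1}\sum_v\max\{\varepsilon_v,0\}\ll\log 2d$.
\end{lemma}

\begin{proof}
If $\varepsilon_v>0$, then $\varepsilon_v\geq(\log p)/d$, so $p\leq Cd$. Apply Mertens' estimate.
\end{proof}

\section{Complexities}\label{sec:complexity}

Let $T\subset G$ be a $\Q$-torus with $T(\R)$ compact. Its splitting field $F$ has bounded degree. Let $D_T$ be the absolute discriminant of $F$, and let $I_T$ be the index of $K_T=K\cap T(\Af)$ in the maximal compact subgroup of $T(\Af)$. The Brauer--Siegel theorem for tori \cite{Tsi12,UY15} bounds the class number of $T$ above and below by positive powers of $D_T$. Since finite subgroups of $T(\Q)$ have bounded order, we obtain
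\begin{equation}\label{eq:BS}
(D_TI_T)^c\ll\#\bigl(T(\Q)\backslash T(\Af)/K_T\bigr)\ll(D_TI_T)^C.
\end{equation}
The next lemma is an analogue of \cite[Lemma~7.2]{Tsi12}.

\begin{lemma}\label{lem:complexity}
If $s=\pi(x)$ and $T=T_x$, then $\Delta(s)\ll(D_TI_T)^C$.
\end{lemma}

\begin{proof}
The group $T(\R)$ fixes $x$, so it is compact. Let $\mu_T$ be as in the proof of Lemma~\ref{lem:kappa}. Its weights on $\fg$ are means of Hodge degrees, so $y=(\dim\fg)!\,\mu_T$ is a cocharacter of $T$ with bounded weights. The Galois conjugates of $y$ span $X_*(T)_\Q$, because $H_x$ is a Mumford--Tate group. Let $N\colon\mathrm{Res}_{F/\Q}\mathbb{G}_m\to T$ be the norm of $y$. For distinct weights $\chi,\chi'$ we have
\[ (\chi/\chi')(N(a))=\prod_{\tau\in\Gal(F/\Q)}\tau(a)^{n_\tau}, \]
where the integers $n_\tau$ are bounded and not all zero.

Fix a valuation $w$ of $F$ with $w(p)=1$, and let $m_p$ be the local factor of $I_T$ at $p$. If $a$ is a unit of $\cO_F\otimes\Z_p$, then $t=N(a)^{m_p}$ lies in $K_p$. We claim that $a$ can be chosen so that
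\[ w(\chi(t)-\chi'(t))\leq w(m_p)+w(D_T)+C, \]
and so that the left side is zero if $p\nmid D_T$ and $p>Cm_p$.

Let $(b_i)$ be a $\Z$-basis of $\cO_F$. Since $\det(\tau b_i)^2=\pm D_T$, some $b_i$ satisfies $w(\sum_\tau n_\tau\tau b_i)\leq w(D_T)+C$. Then $a=\exp(p^2b_i)$ proves the first claim. If $p\nmid D_T$, the maps $\tau$ reduce modulo $w$ to independent linear forms on $\cO_F/p$. The second claim then asks for an $\mathbb{F}_p$-point at which a non-zero polynomial of degree at most $Cm_p$ does not vanish. Such a point exists when $p>Cm_p$.

Choose such an element $t_{\chi'}$ for each $\chi'\neq\chi$. The formula
\[ e_\chi=\prod_{\chi'\neq\chi}\frac{\Ad(t_{\chi'})-\chi'(t_{\chi'})}{\chi(t_{\chi'})-\chi'(t_{\chi'})} \]
shows that $w(\Delta(s))\ll w(m_p)+w(D_T)+1$, and that $w(\Delta(s))=0$ unless $p\mid D_T$ or $p\leq Cm_p$. In the last case $p\leq\max\{C^2,m_p^2\}$. Taking the product over $p$ proves the lemma.
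\end{proof}

\section{Galois action on central translates}\label{sec:galois}

Let $s=\pi(x)\in S(\Qbar)$, and put $H=H_x$, $T=T_x$, $X_H=H(\R)x$ and $\tilde s=[x,1]\in\Sht$. The reflex field $E_H$ has bounded degree. The morphism of Shimura varieties induced by $H\subset G$ is defined over $E_H$. So for every $\sigma\in\Gal(\Qbar/E_H)$,
\begin{equation}\label{eq:conj}
\sigma(\tilde s)=[x',b]\qquad\text{for some }x'\in X_H,\ b\in H(\Af).
\end{equation}
Put $k=E_H(s)$ and define a continuous homomorphism $\varrho\colon\Gal(\Qbar/k)\to K$ by $\sigma(\tilde s)=\tilde s\varrho(\sigma)$. For $t\in T(\Af)$, let $s_t\in\Sh$ be the image of $\tilde st$.

\begin{lemma}\label{lem:central}
\begin{enumerate}[(a)]
\item The image of $\varrho$ lies in $H(\Af)$. Hence $\sigma(\tilde st)=\tilde st\varrho(\sigma)$ for all $t\in T(\Af)$ and $\sigma\in\Gal(\Qbar/k)$.
\item The map $t\mapsto s_t$ is injective on $T(\Q)\backslash T(\Af)/K_T$.
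\end{enumerate}
\end{lemma}

\begin{proof}
(a) By \eqref{eq:conj}, $\varrho(\sigma)=\gamma b$ with $\gamma\in G(\Q)$ and $\gamma x'=x$. Since $\gamma^{-1}H\gamma=H_{x'}\subset H$, the element $\gamma$ lies in the normaliser $N$ of $H$. The image of $\varrho$ in $(N/H)(\Af)$ is thus a compact group consisting of rational points. Being countable, it is finite, and by neatness it is trivial.

(b) If $s_t=s_{t'}$, then $t'^{-1}\gamma t\in K$ for some $\gamma\in G(\Q)$ which fixes $x$. This $\gamma$ lies in the centraliser $Z$ of $H$, and $Z(\R)$ is compact. The image of $\gamma$ in $(Z/T)(\Q)$ lies in a compact subgroup of the full adelic group, so it has finite order. By neatness, $\gamma\in T(\Q)$.
\end{proof}

\section{Proof of Theorems \ref{thm:curves} and \ref{thm:general}}\label{sec:main}

In this section we assume Theorem~\ref{thm:orbits}, whose proof does not depend on it.

\begin{proof}[Proof of Theorem~\ref{thm:general}]
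A Hodge generic point has $\kappa=0$, so we may assume that $0<\dim V<n$. If $G$ has real rank $1$, then $h^\vee-1=n$. By Lemma~\ref{lem:kappa}, the points in question are then special, and the Andr\'e--Oort conjecture \cite[Theorem~1.1]{PST21} applies. So assume that the real rank is at least $2$.

\emph{Subvarieties over $\Qbar$.} Suppose that $S$ and $V$ are defined over a number field $k_0$. Special subvarieties are defined over $\Qbar$, so by Lemma~\ref{lem:kappa}(b) it suffices to consider algebraic points. Shrink the set $V^\circ$ of Theorem~\ref{thm:orbits} so that it is defined over $k_0$ and contains no algebraic point of $V^\an$. Let $s=\pi(x)\in V^\circ(\Qbar)$ satisfy $\kappa(s)>\dim V$, and put $d=d(s)$. We shall show that $d$ is bounded. Then $h(s)$ is bounded by Theorem~\ref{thm:orbits}, and Northcott's theorem leaves finitely many $s$.

For $e\in\End(\fg_\C)$, let $Y_e=\{y\in X^\vee:\operatorname{im}e\subset\Fil^1_y\fg_\C\}$. The set
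\[ \mathcal{Y}=\{(e,y):y\in Y_e,\ \dim_yY_e<n-\dim V\} \]
is constructible. Let $e$ be the sum of the $e_\chi$ with $\fg_\chi\subset\overline{U_x}$. At any $x'\in X_H$, the tangent space of $Y_e$ is contained in $\{\xi\in\fg_{x'}^{-1}:[\xi,\overline{U_x}]=0\}$, which has dimension $n-\kappa(s)$. So $(e,x')\in\mathcal{Y}$.

Let $\sigma\in\Gal(\Qbar/k_0E_H)$ and write $\sigma(s)=\pi(x_\sigma)$ with $x_\sigma\in\cF$. In the notation of \eqref{eq:conj}, there is $\gamma\in G(\Q)$ with $x_\sigma=\gamma x'$ and $\gamma b\in K$. Put
\[ e_\sigma=\gamma e\gamma^{-1}=(\gamma b)e(\gamma b)^{-1}. \]
Then $(e_\sigma,x_\sigma)\in\mathcal{Y}$, and the entries of $\Delta(s)e_\sigma$ are algebraic integers of bounded degree. Every Galois conjugate of the matrix $e_\sigma$ projects onto a sum of weight spaces of $\gamma T\gamma^{-1}$, so it is an orthogonal projector for the Hodge norm at $x_\sigma$. By Lemma~\ref{lem:depth} and Theorem~\ref{thm:orbits}, $e_\sigma$ has multiplicative height at most $d^C$.

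We apply \cite[Corollary~7.2]{HP16} to the definable set
\[ \{(e,y)\in\mathcal{Y}:y\in\cF\cap\pi^{-1}(V)\}. \]
That result concerns a collection of points in such a set whose first coordinates have bounded degree and height at most $B$. If their second coordinates take more than $C_\epsilon B^\epsilon$ values, it provides a continuous path $(e(\tau),y(\tau))$ in the set, with $e(\tau)$ semialgebraic, $y(\tau)$ non-constant and $y(0)$ equal to one of those values. There are at least $cd$ distinct points $x_\sigma$, so such a path exists if $d$ is large.

The complex Zariski closure of the path $e(\tau)$ has dimension at most $1$. The part of $\mathcal{Y}$ above it projects into an algebraic set $Y\subset X^\vee$ with $\dim Y\leq n-\dim V$. Some $x_\sigma$ is a non-isolated point of $Y\cap\pi^{-1}(V)$, so $\sigma(s)\in V^\an$ by Lemma~\ref{lem:AS}. This contradicts the choice of $V^\circ$.

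\emph{Other subvarieties.} For completeness we include the argument, which goes back to Bombieri, Masser and Zannier \cite{BMZ08}. Let $\Omega\neq\Qbar$ be an algebraically closed field of definition for $V$ of least transcendence degree. Choose an algebraically closed subfield $\Omega_0$ over which $\Omega$ has transcendence degree $1$. The closure $V'$ of $V$ over $\Omega_0$ is Hodge generic of dimension $\dim V+1$.

By Lemma~\ref{lem:kappa}(b), a point $s\in V$ with $\kappa(s)>\dim V$ lies on a special subvariety $Z$ with $\dim Z\leq n-\dim V'$. The closure of $s$ over $\Omega_0$ lies in $V'\cap Z$. Either it is a point of $V(\Omega_0)$, or it lies in $V'^{\an}$ by Lemma~\ref{lem:AS}. The set $V(\Omega_0)$ is not dense in $V$. The closures of the second kind lie in a proper closed subset of $V'$ defined over $\Omega_0$, which cannot contain $V$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:curves}]
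We may pass to the adjoint group and assume that $S=\prod S_i$, with $\Q$-simple groups $G_i$. Then $U_x=\bigoplus U_{x_i}$ and $\kappa(s)=\sum\kappa(s_i)$.

Let $s\in\Sigma$. By Lemma~\ref{lem:kappa}(b) and (c), $\kappa(s)\geq\dim X_2^+\geq1$. Suppose that $\kappa(s)=1$. Then $\dim X_2^+=1$, and by (d) we have $\Ad(g)\fh_2^{-1}=\fg_i^{-1}$ for some one-dimensional $S_i$. The $\Q$-simple Lie algebra $\Ad(g)\fh_2$ then contains, over $\C$, a simple ideal of $\fg_{i,\C}$. So it equals $\fg_i$ and $H_2$ is normal, which is excluded. Hence $\kappa(s)\geq2$.

It follows that either $\kappa(s_i)\geq2$ for some $i$, or $s$ projects to a special point in a product of two one-dimensional factors. The projection of $V$ to any product of factors is a Hodge generic point or is dense in a Hodge generic curve. In the first case it contains no point of either kind. In the second it has finite fibres, and it contains finitely many such points by Theorem~\ref{thm:general} and the Andr\'e--Oort conjecture.
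\end{proof}

\section{Points with a given Galois representation}\label{sec:count}

Let $d,h\geq2$, let $k\supset E$ be a number field of degree at most $d$, and let $\varrho\colon\Gal(\Qbar/k)\to K$ be a homomorphism. Let $\Xi$ be the set of $s\in\Sh(k)$ with $h(s)\leq h$ which have a lift $\tilde s\in\Sht$ such that $\sigma(\tilde s)=\tilde s\varrho(\sigma)$ for all $\sigma$. We fix one such lift for each $s\in\Xi$.

\begin{proposition}\label{prop:count}
We have $\#\Xi\leq(dh)^C$.
\end{proposition}

Choose a power $\cL$ of $\omega$ which is very ample on $\Sh^*$, and sections $f_0,\dots,f_\nu$ of $\cL$ over $E$ which vanish on the boundary and embed $\Sh$. Their Hodge norms are bounded, and we scale them so that their non-archimedean norms are at most $1$. Degrees of subvarieties are taken with respect to $\cL$ on Baily--Borel compactifications.

Let $K_\ell(J)$ be the subgroup of $K_\ell$ which acts trivially on $\Lambda/\ell^J\Lambda$, and let $\Sh_J$ be the corresponding Galois cover of $\Sh$. If $g\in G(\Q_\ell)$ and $K_\ell(J)\subset gK_\ell g^{-1}$, translation by $g$ induces a finite \'etale $E$-morphism $\varphi_g\colon\Sh_J\to\Sh$. It extends to the Baily--Borel compactifications and preserves $\omega$. Fix a regular cocharacter $\lambda$ of $G_{\Q_\ell}$ and put $a=\lambda(\ell)$.

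In the next two lemmas, $W\subset\Sh$ is an irreducible subvariety over $\Qbar$ of dimension $w\geq1$ which meets $\Xi$, and $B=dh\deg W$.

\begin{lemma}\label{lem:hecke}
For each $q\geq2$ there is $J\ll\log(qB)$ with the following property. For every component $W_J$ of $\varphi_1^{-1}(W)$, there are $m\leq J$ and $g\in K_\ell a^m$ such that $\varphi_g$ is defined on $\Sh_J$ and takes more than $q$ values on a general fibre of $W_J\to W$.
\end{lemma}

\begin{proof}
We suppose that $W\subset S$; the finitely many other components of $\Sh$ are handled identically. Since $K_\ell$ permutes the $W_J$ transitively, it suffices to treat one of them.

\emph{A small element of the monodromy group.} By Lemma~\ref{lem:depth}, some smooth point of $W(\C)$ near $\Xi$ has a lift $x_0$ at distance $O(\log B)$ from the base point. Cutting by general hyperplanes, we find an irreducible curve $A\subset W$ through this point with $\deg A\leq\deg W$. Its volume is $O(B)$ \cite{Mum77}.

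Let $\tilde A$ be a component of $\pi^{-1}(A)$ through $x_0$. By the theorem of Hwang and To \cite{HT02}, the part of $\tilde A$ within distance $R\geq1$ of $x_0$ has volume $\gg e^{cR}$. For some $R\ll\log B$ this exceeds the volume of $A$. That part then contains two distinct points $x_1$ and $\gamma x_1$, with $\gamma\in\Gamma$, above a smooth point of $W$. It follows that $\gamma$ stabilises the component $\tilde W$ of $\pi^{-1}(W)$ which contains $\tilde A$. Since $\gamma$ moves the base point by $O(\log B)$, its entries are at most $B^C$. Hence $\gamma\notin K_\ell(j)$ for some $j\ll\log B$.

\emph{Choice of $g$.} Let $i$ be least with $\ell^i\geq q$. The $\ell$-adic logarithm $\eta$ of $\gamma^{\ell^i}$ has norm $\gg\ell^{-i-j}$. Let $\mathrm{pr}$ be the projection of $\fg_{\Q_\ell}$ onto the sum of the positive weight spaces of $\lambda$. If $g=ba^m$ with $b\in K_\ell$ and $\gamma^{\ell^i}\in gK_\ell g^{-1}$, then $\mathrm{pr}(\Ad(b^{-1})\eta)$ has norm $\ll\ell^{-m}$.

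The maps $\mathrm{pr}\circ\Ad(b^{-1})$ have no common kernel, because $K_\ell$ is Zariski dense and a Borel subalgebra contains no non-zero ideal of $\fg_{\Q_\ell}$. So for $m=i+j+O(1)$ we can choose $b$ with $\gamma^{\ell^i}\notin gK_\ell g^{-1}$. As $K_\ell$ is a pro-$\ell$ group, $\gamma^u\notin gK_\ell g^{-1}$ for $0<u\leq\ell^i$. Take $J$ to be a large fixed multiple of $m$, and $W_J$ to be the image of $\tilde W\times\{1\}$.

\emph{The values are distinct.} Let $x\in\tilde W$ be very general. Then $\gamma$ normalises $H_x$, and a power of $\gamma$ lies in $H_x$ by the theorem of Deligne and Andr\'e on monodromy groups \cite[Theorem~1]{And92}. By neatness, $\gamma\in H_x(\Q)$.

The points $[x,\gamma^u]=[\gamma^{-u}x,1]$, for $0\leq u\leq\ell^i$, lie in one fibre of $W_J\to W$. Suppose that two of them have the same image under $\varphi_g$. Then $\beta\gamma^u\in gKg^{-1}$ for some $0<u\leq\ell^i$ and some $\beta\in G(\Q)$ which fixes $x$. The element $\beta$ centralises $H_x$, so it commutes with $\gamma$. It therefore lies in a compact subgroup of $G(\R)\times G(\Af)$, and its eigenvalues lie in $1+\ell\,\overline\Z_\ell$. Hence $\beta=1$, contrary to the choice of $g$.
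\end{proof}

\begin{lemma}\label{lem:det}
The set $\Xi\cap W$ lies in a proper closed subset of $W$ whose components have total degree at most $B^C$.
\end{lemma}

\begin{proof}
Let $q=\lceil B^{C_0}\rceil$, with $C_0$ to be chosen, and apply Lemma~\ref{lem:hecke} with $q^\nu$ in place of $q$. For $s\in\Xi\cap W$, let $y_s\in\Sh_J$ be the image of $\tilde s$.

By \eqref{eq:liouville}, we can cover $\Xi$ by $O((dh)^n)$ coordinate polydiscs $P$ such that the concentric polydiscs $8P$ lie in $\Sh(\C)$. Divide $\Xi\cap W$ into classes according to the polydisc $P$ containing $s$, the sheet of $\Sh_J$ over $8P$ containing $y_s$, and a component $W_J$ containing $y_s$. There are at most $(qB)^C$ classes. Fix one, with its $W_J$ and $g$.

Choose $w+1$ of the sections $\varphi_1^*f_i$, say $p_0,\dots,p_w$, which are algebraically independent on $W_J$. The ratios of the $\varphi_g^*f_i$ generate an extension of $\Qbar(W)$ of degree greater than $q^\nu$. So one of these ratios, say $f/f'$, has degree greater than $q$. The sections
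\[ p_0^{\alpha_0}\cdots p_w^{\alpha_w}f^jf'^{\,q-j},\qquad\alpha_0+\dots+\alpha_w=q,\quad0\leq j\leq q, \]
of $\cL^{2q}$ are then linearly independent on $W_J$. Call them $F_1,\dots,F_N$, so that $N\asymp q^{w+1}$.

We claim that, if $C_0$ is large, a non-zero linear combination of the $F_i$ vanishes at all the $y_s$ in our class. Otherwise there are points $y_1,\dots,y_N$ among them with $\delta=\det(F_i(y_j))\neq0$. By (H2), the height of $\varphi_g(y_j)$ is at most $h+O(J)$. Give $\cL^{2q}=\varphi_1^*\cL^q\otimes\varphi_g^*\cL^q$ the pulled back norms. If $k'\supset k$ is a number field over which the $y_j$ are defined, the product formula gives
\begin{equation}\label{eq:product}
\frac1{[k':\Q]}\sum_v\log\|\delta\|_v\geq-CNq(h+J).
\end{equation}
Each non-archimedean term is at most $0$, and each archimedean term is at most $CNq$.

Now let $v$ be the restriction to $k'$ of some $\sigma\in\Gal(\Qbar/k)$. Such $v$ make up a proportion at least $1/d$ of the complex embeddings of $k'$. We have $\sigma(y_j)=y_j\varrho(\sigma)$ with the same $\varrho(\sigma)$ for all $j$. So the points $\sigma(y_j)$ again lie on a single sheet over $8P$, above the same points of $W\cap P$.

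By the Schwarz--Pick lemma, the part of this sheet over $4P$ lifts to a set of bounded diameter in the symmetric domain. So $\omega$ has a holomorphic frame there whose norm lies between $C^{-1}$ and $C$. In this frame the $F_i$ are holomorphic functions on $4P$ bounded by $C^q$. On $P$ they differ by at most $C^q2^{-r}$ from their Taylor polynomials of degree less than $r$ in the coordinates $z$.

The Zariski closure of $z(W)$ has dimension at most $w$ and degree $O(\deg W)$. By Chardin's bound for Hilbert functions \cite{Cha89}, the polynomials of degree less than $r$ restrict to a space of dimension at most $Cr^w\deg W$ on it. Choose
\[ r\asymp q\,(q/\deg W)^{1/w} \]
so that this is at most $N/2$. The matrix $(F_i(\sigma y_j))$ is then within $C^q2^{-r}$, entry by entry, of a matrix of rank at most $N/2$. At least half of its singular values are thus at most $NC^q2^{-r}$, and all of them are at most $NC^q$. Hence $\log\|\delta\|_v\leq CNq-cNr$.

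Substituting into \eqref{eq:product} gives
\[ (q/\deg W)^{1/w}\ll d\,(h+\log(qB)), \]
which is false when $C_0$ is large. This proves the claim.

The zero locus of the resulting section is a proper closed subset of $W_J$, of degree at most $2q\deg W_J\leq(qB)^C$. Project these loci to $W$ and take the union over all classes.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:count}]
Start from the components of $\Sh$ and apply Lemma~\ref{lem:det} to every positive-dimensional component which meets $\Xi$. After $n$ rounds, $\Xi$ lies in a finite set with at most $(dh)^C$ elements.
\end{proof}

\section{Height bound for tangent subspaces}\label{sec:height}

The bracket $\gr^1\cV\otimes\gr^{-1}\cV\to\gr^0\cV$ is algebraic. So $\kappa$ is a function on the Grassmann bundles of $\cT$ which is lower semicontinuous for the Zariski topology.

\begin{proposition}\label{prop:height}
Let $V\subset S$ be a Hodge generic subvariety over $\Qbar$ of positive dimension. There is a dense open subset $V^\circ\subset V$ such that
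\[ h(s)\ll\max\{1,-\adeg U\} \]
for all $s\in V^\circ(\Qbar)$ and all $\Qbar$-subspaces $U\subset\cT_s$ with $\kappa(U)\geq\dim V$.
\end{proposition}

\begin{proof}
Let $\cW$ be an irreducible $\Qbar$-subvariety of one of the Grassmann bundles of $\cT|_V$. Suppose that $\cW$ dominates $V$ and that $\kappa\geq\dim V$ at some point of $\cW$, and hence on a dense open subset. By Noetherian induction, it suffices to prove the inequality on a dense open subset of each such $\cW$.

Let $\cU$ be the tautological subbundle on $\cW$ and let $\beta$ be its second fundamental form. Let $\zeta$ be a tangent vector at a smooth point $(\pi(x),U)$ of $\cW$, with image $\xi\in\fg_x^{-1}$. By Griffiths' formula, the curvature form $\Theta$ of $\det\cU^\vee$ is given, up to a positive constant, by
\[ \Theta(\zeta,\bar\zeta)=\sum_i\bigl(\|[\bar\xi,u_i]\|^2+\|\beta_\zeta(u_i)\|^2\bigr), \]
where $(u_i)$ is an orthonormal basis of $U$. In particular $\Theta\geq0$.

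We claim that $\Theta$ is positive definite somewhere. Suppose not. Choose a Euclidean open subset of the smooth locus, not meeting the preimage of $V^\an$, on which $\Theta$ has constant rank and $\kappa\geq\dim V$. Since $\Theta$ is a closed $(1,1)$-form, its kernel foliates this set by complex submanifolds of positive dimension.

On $\fg^{-1}$, the flat connection is the sum of the Chern connection and the adjoint of the Higgs field. Along a leaf, the first preserves $\cU$ because $\beta_\zeta=0$, and the second kills $\cU$ because $[\bar\xi,U]=0$. So on a local lift of the leaf, $U$ is a constant subspace of $\fg_\C$. The lifted leaf therefore maps injectively into
\[ \{y\in X^\vee:\overline U\subset\Fil^1_y\fg_\C\}\cap\pi^{-1}(V). \]
The first of these sets is algebraic. Its tangent space at a point of the leaf has dimension at most $n-\kappa(U)\leq n-\dim V$. By Lemma~\ref{lem:AS}, the leaf maps into $V^\an$. This contradiction proves the claim.

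Take the closure of $\cW$ in the Grassmann bundle over $\Shb$, and let $\overline\cW$ be a resolution of it. Let $\phi$ be a local weight of the metric on $\det\cU^\vee$, and let $f$ be a local equation for the preimage of $D$. Away from $f=0$, the function $\phi$ is plurisubharmonic and is $O(\log\log(1/|f|))$. So $\phi+\epsilon\log|f|$ extends plurisubharmonically for each $\epsilon>0$. By the maximum principle, $\phi$ is locally bounded above, and it extends as well.

Thus $\det\cU^\vee$ has a semipositive singular metric on $\overline\cW$ which is smooth and strictly positive on a non-empty open set. A line bundle with such a metric is big \cite[Theorem~1.2]{Bou02}. By Kodaira's lemma, $(\det\cU^\vee)^m\otimes\omega^{-1}$ has a non-zero section over $\Qbar$ for some $m>0$. Away from its zeros we obtain
\[ h(s)\leq-m\,\adeg U+O(\log h(s)), \]
which gives the required inequality.
\end{proof}

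\section{Galois orbits}\label{sec:orbits}

Assume that $G$ has real rank at least $2$. Let $x\in\cF$ be such that $s=\pi(x)$ is algebraic. We use the notation of Section~\ref{sec:galois} and write $d$, $h$, $\Delta$ for $d(s)$, $h(s)$, $\Delta(s)$. Let $F$ be the splitting field of $T$.

\begin{proposition}\label{prop:delta}
We have $\Delta\leq(dh)^C$.
\end{proposition}

\begin{proof}
Let $t\in T(\Af)$. Translation by $t$ gives an isomorphism $\det\cT_s\to\det\cT_{s_t}$. It is defined over $k$, because $t$ commutes with the image of $\varrho$. It is an isometry at the archimedean places.

Let $\chi_0$ be the character by which $T_{\Qbar}$ acts on $\det\cT_s$. By Proposition~\ref{prop:HT}(i) and (ii), the isomorphism multiplies the Hodge--Tate norm at $v\colon kF\to\C_p$ by $|v(\chi_0)(t_p)|^{-1}$. For each $p$ the product of these factors over $v$ is $1$, because $T$ has no non-trivial character defined over $\Q$.

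By Proposition~\ref{prop:HT}(iv), the norm $\|\cdot\|_v$ is multiplied by the same factor, up to an error whose logarithm is $O((\log p)/p)$. This error lies in the value group of $kF$ at $v$. Lemma~\ref{lem:round} therefore gives
\[ h(s_t)\leq h+O(\log d). \]

By Lemma~\ref{lem:central} and Proposition~\ref{prop:count}, the group $T(\Q)\backslash T(\Af)/K_T$ has at most $(dh)^C$ elements. Now apply \eqref{eq:BS} and Lemma~\ref{lem:complexity}.
\end{proof}

Let $L$ be the centraliser of $T$ in $G$ and let $X'=L(\R)^+x$. Let $H'$ be the generic Mumford--Tate group on $X'$. Then $X'=H'(\R)^+x$ is a pre-special subvariety and $H\subset H'\subset L$. In particular, $T$ is central in $H'$.

\begin{lemma}\label{lem:special}
There is a pre-special point $x_0\in X'$ whose Mumford--Tate torus $T_0$ satisfies $D_{T_0}I_{T_0}\leq(dh)^C$.
\end{lemma}

\begin{proof}
Choose a Cartan subalgebra $\mathfrak{t}$ of the compact stabiliser of $x$ which contains $\Lie T(\R)$. It is a Cartan subalgebra of $\fg_\R$ and lies in $\mathfrak{l}_\R=\Lie L(\R)$. Call a regular semisimple element \emph{very regular} if distinct roots take distinct values on it. All pairs $(x,\mathfrak{t})$ are $G(\R)$-conjugate. So $\mathfrak{t}$ contains a unit vector $\eta$, for the Hodge norm at $x$, such that every element within a fixed distance $c$ of $\eta$ is very regular.

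Let $e_0$ be the projector for the trivial character of $T$. It is the orthogonal projector onto $\mathfrak{l}$, and $\Delta e_0\Lambda\subset\Lambda\cap\mathfrak{l}$. By Lemma~\ref{lem:depth} and Proposition~\ref{prop:delta}, there is $R\leq(dh)^C$ such that every point of $\mathfrak{l}_\R$ is within distance $cR$ of $\Lambda\cap\mathfrak{l}$. Choose $\xi\in\Lambda\cap\mathfrak{l}$ within distance $cR$ of $R\eta$.

The segment from $R\eta$ to $\xi$ lies in $\mathfrak{l}_\R$ and consists of very regular elements. So $\xi\in\Ad(g)\mathfrak{t}$ for some $g\in L(\R)^+$. The point $x_0=gx$ then factors through the maximal $\Q$-torus which centralises $\xi$.

As $\xi$ is very regular, $T_0$ lies in the unit group of the algebra $\Q[\operatorname{ad}\xi]$. The order $\Z[\operatorname{ad}\xi]$ preserves $\Lambda$ and has absolute discriminant at most $(dh)^C$. This bounds $D_{T_0}$, and also the index $m$ of this order in the maximal order. An element of the maximal compact subgroup of $T_0(\Af)$ lies in $K$ if it is congruent to $1$ modulo $\ell m$ in the maximal order. Hence $I_{T_0}\leq(\ell m)^{\dim\fg}$.
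\end{proof}

Let $e$ be the sum of the $e_\chi$ with $\fg_\chi\subset U_x$, and put $U_s=e\cT_s$. By Lemma~\ref{lem:kappa}(a), this is a $\Qbar$-subspace with $\kappa(U_s)=\kappa(s)$.

\begin{proposition}\label{prop:lower}
For every $\epsilon>0$ we have $-\adeg U_s\leq C_\epsilon(dh)^\epsilon$.
\end{proposition}

\begin{proof}
Let $x_0$ be as in Lemma~\ref{lem:special} and put $s_0=\pi(x_0)$. By \cite[Theorem~1.2]{PST21}, a special point with torus $T_0$ has height $\ll_\epsilon(D_{T_0}I_{T_0})^\epsilon$. Hence
\begin{equation}\label{eq:cm}
h(s_0)\ll_\epsilon(dh)^\epsilon.
\end{equation}

Let $Z$ be the image of $X'\times\{1\}$ in the Shimura variety of $H'$ at level $K\cap H'(\Af)$, and let $z,z_0\in Z$ be the images of $x,x_0$. The point $z$ is defined over $k$ by Lemma~\ref{lem:central}(a). The point $z_0$ has degree at most $(dh)^C$ by \eqref{eq:BS}. Choose a number field $k'\supset kF$ of degree at most $(dh)^C$ over which both points, and hence $Z$, are defined.

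\emph{Passing from $s$ to $s_0$.} The flat bundle $e\cV|_Z$ projects isomorphically onto $e\cT|_Z$. The monodromy of its determinant factors through an arithmetic subgroup of $H'/H'^{\mathrm{der}}$. This torus is compact over $\R$, so the monodromy is trivial by neatness. Let $u$ be a horizontal generator of the determinant over $k'$.

At each archimedean place, $u$ is a flat section of pure Hodge type, so its Hodge norm is constant on $Z$. Its Hodge--Tate norms are constant by Proposition~\ref{prop:HT}(iii). Therefore Proposition~\ref{prop:HT}(iv) and Lemma~\ref{lem:round} give
\begin{equation}\label{eq:transport}
\adeg U_s=\adeg U_0+O(\log(dh)),\qquad\text{where }U_0=e\cT_{s_0}.
\end{equation}

\emph{The degree at $s_0$.} Put $U_1=(1-e)\cT_{s_0}$, and let $u_0,u_1$ generate $\det U_0,\det U_1$ over $k'$. At the archimedean places $U_0$ and $U_1$ are orthogonal. At any other place, $\Delta e$ and $\Delta(1-e)$ preserve the unit ball of the Hodge--Tate norm, by Proposition~\ref{prop:HT}(ii). Hence
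\[ |u_0\wedge u_1|_v\geq|\Delta|_v^n\,|u_0|_v\,|u_1|_v. \]
Using Proposition~\ref{prop:HT}(iv) and Lemma~\ref{lem:round} again, we obtain
\[ \adeg U_0+\adeg U_1\geq\adeg\cT_{s_0}-n\log\Delta-O(\log(dh)). \]
Here $\adeg\cT_{s_0}\geq-h(s_0)$, while $\adeg U_1\leq Ch(s_0)$ by (H1). With Proposition~\ref{prop:delta}, this gives $-\adeg U_0\leq C(h(s_0)+\log(dh))$. The result now follows from \eqref{eq:cm} and \eqref{eq:transport}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:orbits}]
Take $V^\circ$ from Proposition~\ref{prop:height}, and let $s\in V^\circ(\Qbar)$ satisfy $\kappa(s)\geq\dim V$. Propositions \ref{prop:height} and~\ref{prop:lower} give $h\ll_\epsilon(dh)^\epsilon$ for every $\epsilon>0$. Hence $h\ll_\epsilon d^\epsilon$ for every $\epsilon>0$. Proposition~\ref{prop:delta} then gives $\Delta\ll d^C$.
\end{proof}

\end{document}
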